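# Almost all predicates are approximation resistant on satisfiable instances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a perfect-completeness counterpart of Chan's theorem. A predicate that is invariant under a pairwise independent subgroup and has no Abelian embedding is approximation resistant on satisfiable instances. We deduce that almost every Boolean predicate is approximation resistant on satisfiable instances. We also obtain satisfiable Label Cover with alphabet size $R$ and soundness $R^{-1/2+o(1)}$, and improve the NP-hardness of satisfiable Max-$k$-CSP from $2^{\tilde O(k^{1/3})}/2^k$ to $O(k^2)/2^k$. All results are unconditional.

## 1. Background and results

Let $G$ be a nonzero finite vector space over $\mathbb F_p$. A *literal* is an expression $v+b$, where $v$ is a $G$-valued variable and $b\in G$. An *instance* is a list of $k$-tuples of literals, each tuple on distinct variables. Its *value* for a predicate $P\subseteq G^k$ is the largest fraction of tuples that an assignment can place in $P$.

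We call $P$ *approximation resistant on satisfiable instances* if, for every $\varepsilon>0$, it is NP-hard to distinguish value $1$ from value at most $|P|/|G|^k+\varepsilon$.

A subgroup $C\le G^k$ is *pairwise independent* if it projects onto $G^2$ in every pair of coordinates. A set $Q\subseteq G^k$ has *no Abelian embedding* if any maps $\sigma_1,\dots,\sigma_k$ from $G$ to an Abelian group that satisfy $\sum_j\sigma_j(x_j)=0$ on $Q$ are all constant. We write $Q_S$ for the projection of $Q$ to the coordinates in $S$.

### Previous results

**Pairwise independence.** Chan [Cha] proved that predicates containing a pairwise independent subgroup are approximation resistant with completeness $1-\varepsilon$. This followed Unique-Games-based results in [ST, AM]. The loss of completeness is necessary in his theorem, since Gaussian elimination solves satisfiable instances of a subgroup predicate.

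**Random predicates.** Håstad [Hås] showed under the Unique Games Conjecture that a random predicate is approximation resistant. Austrin and Håstad [AH] extended this to random predicates with $O(k^2)$ accepting inputs. Both results have imperfect completeness. To my knowledge, the satisfiable case has been open even for uniformly random predicates.

**Label Cover.** With alphabet size $R$ and imperfect completeness, soundness $R^{-c+o(1)}$ is known for $c=1/6$ [KS], $c=1/2$ [Cha] and $c=1$ [MZ]. Minzer and Zheng [MZ, §1.3] ask for perfect completeness. In that setting they know of nothing better than the small exponent from parallel repetition.

**Satisfiable Boolean Max-$k$-CSP.** The best NP-hardness is $2^{\tilde O(k^{1/3})}/2^k$, due to Huang [Hua], improving on Håstad and Khot [HK]. The bound $O(k^3)/2^k$ is known under the V Label Cover conjecture [BG], and $O(k)/2^k$ is known for dictatorship tests [TY, BKT]. Algorithms achieve $\Omega(k/2^k)$ [CMM], now with leading constant $1$ [Bak].

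In 2026, Fei, Minzer and Wang proved the 4-to-1 conjecture [FMW], and OpenAI released proofs of the 2-to-1 and Unique Games conjectures [OAI]. These are not known to imply the theorems below, and we do not use them.

### New results

**Theorem 1.** Let $k\ge3$, let $C\le G^k$ be pairwise independent, and let $Q\subseteq G^k$ be nonempty with $Q+C=Q$. For every $\varepsilon>0$ there is a polynomial-time reduction from 3SAT to instances with the following properties.

* If the formula is satisfiable, some assignment places every tuple in $Q$.
* If it is not, then for every assignment and every $S\subseteq[k]$ such that $Q_S$ has no Abelian embedding, the $S$-coordinates of a random tuple are within total variation distance $\varepsilon$ of uniform.

In particular, if $Q$ has no Abelian embedding, every $P\supseteq Q$ is approximation resistant on satisfiable instances.

**Theorem 2 (random predicates).** Let $P\subseteq\mathbb F_2^k$ contain each point independently with probability $\lambda$, where $\min(\lambda,1-\lambda)\ge2^{-k^{1/3}/5}$. With probability $1-o(1)$ as $k\to\infty$, $P$ is approximation resistant on satisfiable instances.

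**Theorem 3 (Label Cover).** For all large $R$, it is NP-hard to distinguish Label Cover instances with alphabets of size at most $R$ and value $1$ from those of value $O(\log^3R/\sqrt R)$.

**Theorem 4 (few queries).**

(a) For every $k\ge3$, some Boolean $k$-ary predicate with at most $2k(k+1)$ accepting inputs is approximation resistant on satisfiable instances. Over an alphabet of size $q=p^s$, the same holds with at most $q\max(q,pk)(1+ks)$ accepting inputs.

(b) For every $k\ge4$, NP has a PCP with logarithmic randomness, $k$ adaptive bit queries, perfect completeness and soundness $8k/2^k$.

Theorem 4(b) is optimal up to a constant factor unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Two gaps remain. The Boolean bound in Theorem 4(a) is a factor $O(k)$ from the algorithms. Theorem 3 reaches exponent $1/2$, whereas [MZ] ask for $1-o(1)$.

### The idea

We start from Chen's hypergraph dictatorship test [Che], which builds on [GLST, HK]. It replaces independent noise by a product $y\wedge z$. The auxiliary function $y$ decides where the noise falls, so that honest proofs always pass. Soundness is then proved with Gowers norms. Chen suggests seeking a conditional PCP from his test, and Theorem 4 gives an unconditional one. He does not consider the questions in Theorems 1–3.

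In our test, auxiliary functions $y$ hash a tuple of Label Cover labels into cells, and each cell receives independent noise from $Q$. The noise therefore has bounded degree in the labels, however many labels there are. This lets us use a low-degree long code, as in [DG]. On that code, restricting the dependence on one label barely changes the average of any polynomial phase (Lemma 8). A direct sum of many such codes has the covering property of [KS], and the Gowers inverse theorem then transfers the conclusion from polynomial phases to arbitrary proofs.

## 2. Tools

Write $e(t)=\exp(2\pi\sqrt{-1}\,t)$ and $\zeta=e(1/p)$. Averages and norms use the uniform measure unless stated otherwise. We use three known theorems.

A Label Cover instance is a bipartite multigraph on $U\cup V$. Each edge $(u,v,\pi)$ carries a map $\pi:A\to A'$ and requires $\pi(\text{label of }u)=\text{label of }v$.

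**Fact A** [AS, ALMSS, Raz]. For every $\sigma>0$ there are finite sets $A,A'$ and a polynomial-time reduction from 3SAT to Label Cover that gives value $1$ on satisfiable formulas and value less than $\sigma$ otherwise.

Let $T_{1-\eta}$ be the operator that resamples each coordinate independently with probability $\eta$.

**Fact B** [BKLM, Theorem 1]. Let $\mu$ be a distribution on $G^S$ with uniform marginals whose support has no Abelian embedding. For every $\varepsilon>0$ there is $\delta'>0$ such that, for all $N$ and all 1-bounded $h_j:G^N\to\mathbb C$,
$$\Big|\mathbb E_{\mu^{\otimes N}}\prod_{j\in S}h_j\Big|\ge\varepsilon\quad\Longrightarrow\quad\langle h_j,T_{1-\delta'}h_j\rangle\ge\delta'\ \text{ for all }j.$$

The source takes $N$ large; dummy coordinates remove that restriction. It follows that for every $\varepsilon>0$ there is $\eta>0$, independent of $N$, with
$$\Big|\mathbb E\prod_jh_j-\mathbb E\prod_jT_{1-\eta}h_j\Big|\le\varepsilon. \tag{1}$$
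To see this, replace the functions one at a time. The function $h'=(h_j-T_{1-\eta}h_j)/2$ is 1-bounded, and $\langle h',T_{1-\delta'}h'\rangle\le\max_d(1-\delta')^d(d\eta)^2$. For small $\eta$ this is less than $\delta'$.

For a finite $\mathbb F_p$-space $\Omega$ and $r\ge2$, the Gowers norm of $F:\Omega\to\mathbb C$ is given by
$$\|F\|_{U^r}^{2^r}=\mathbb E_{x,h_1,\dots,h_r}\prod_{I\subseteq[r]}\mathrm{conj}^{|I|}F\Big(x+\sum_{j\in I}h_j\Big).$$
It is a translation-invariant norm. So every operator $F\mapsto\mathbb E_w\,c(w)F(\cdot+w)$ with $|c|\le1$ is a contraction in both $U^r$ and $L^\infty$. Bounding all but two factors by $\|F\|_\infty$ gives
$$\|F\|_{U^r}^{2^r}\le\|F\|_\infty^{2^r-2}\|F\|_2^2. \tag{2}$$

A *polynomial of degree at most $d$* is a map $P:\Omega\to\mathbb R/\mathbb Z$ with $\Delta_{h_1}\cdots\Delta_{h_{d+1}}P=0$ for all $h_j$. Here $\Delta_hP(x)=P(x+h)-P(x)$.

**Fact C** [TZ]. For all $p,r,\varepsilon$ there is $c>0$, independent of $\Omega$, such that every 1-bounded $F$ with $\|F\|_{U^r}\ge\varepsilon$ has $|\langle F,e(P)\rangle|\ge c$ for some polynomial $P$ of degree at most $r-1$. Moreover, $P-P(0)$ takes values in $p^{-(r-1)}\mathbb Z/\mathbb Z$.

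The next three lemmas are standard.

**Lemma 5.** For all $p,r,\varepsilon$ there is $K$ such that every 1-bounded $F$ satisfies $\|F-\Phi\|_{U^r}\le\varepsilon$ for some 1-bounded $\Phi=\sum_sc_se(P_s)$ with $\deg P_s\le r-1$ and $\sum_s|c_s|\le K$.

*Proof.* Let $\Phi$ be the conditional expectation of $F$ given a list of polynomials, initially empty. While $\|F-\Phi\|_{U^r}>\varepsilon$, apply Fact C to $(F-\Phi)/2$ and add the resulting polynomial, normalized to vanish at $0$. Each step raises $\|\Phi\|_2^2$ by at least $c^2$, so the process stops after $t\le c^{-2}$ steps. Then $\Phi$ is a 1-bounded function of a point of the group $(p^{-(r-1)}\mathbb Z/\mathbb Z)^t$. Expand it in the characters of that group. ∎

**Lemma 6.** If $\mathcal C\le\Omega^k$ is pairwise independent and $F_1,\dots,F_k$ are 1-bounded, then $|\mathbb E_{c\in\mathcal C}\prod_jF_j(c_j)|\le\|F_1\|_{U^{k-1}}$.

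*Proof.* Replace $c$ by $c+c^{(2)}+\dots+c^{(k)}$, where the $c^{(j)}$ are independent and uniform in $\{c\in\mathcal C:c_j=0\}$. The factor $F_j$ does not depend on $c^{(j)}$, so $k-1$ applications of Cauchy–Schwarz remove $F_2,\dots,F_k$. By pairwise independence each $c^{(j)}_1$ is uniform in $\Omega$. What remains is therefore the Gowers norm of $F_1$. ∎

**Lemma 7.** For every finite set $\Sigma$ and every $\Psi:\Sigma^M\to\mathbb C$,
$$\mathbb E_{i\in[M]}\max_{\xi\in\Sigma}\big|\mathbb E[\Psi\mid x_i=\xi]-\mathbb E\Psi\big|^2\le|\Sigma|\,\|\Psi\|_\infty^2/M.$$

*Proof.* The functions $\psi_i=\mathbb E[\Psi\mid x_i]-\mathbb E\Psi$ are projections of $\Psi$ onto orthogonal subspaces. Hence $\sum_i\|\psi_i\|_2^2\le\|\Psi\|_2^2$. Also $\|\psi_i\|_\infty^2\le|\Sigma|\|\psi_i\|_2^2$. ∎

## 3. Restricting polynomial phases

An *$(n,D)$-space* is a finite $\mathbb F_p$-space $\Omega$ with commuting linear idempotents $J_1,\dots,J_n$, such that $\Omega$ is spanned by vectors that are each fixed by all but at most $D$ of the $J_\tau$. For $h:\Omega\to\mathbb C$ define the seminorm
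$$\operatorname{dev}_\tau(h)=\max_{x\in\Omega}\big|\mathbb E_{w\in J_\tau\Omega}\,h(x+w)-\mathbb E_\Omega h\big|.$$
A subspace $\Omega'\supseteq J_\tau\Omega$ is a union of cosets of $J_\tau\Omega$, so
$$|\mathbb E_{\Omega'}h-\mathbb E_\Omega h|\le\operatorname{dev}_\tau(h). \tag{3}$$

**Lemma 8.** For all $d,D,\varepsilon$ there is $n_0$ with the following property. On every $(n,D)$-space with $n\ge n_0$, every polynomial $P$ of degree at most $d$ satisfies $\mathbb E_{\tau\in[n]}\operatorname{dev}_\tau(e(P))\le\varepsilon$.

The bound $n_0$ does not depend on $\dim\Omega$. The proof adapts the observation of Bogdanov and Viola [BV] that a biased polynomial can be recovered from its derivatives.

*Proof.* We induct on $d$. The case $d=0$ is trivial. For $d\ge1$, the form $\Lambda(h_1,\dots,h_d)=\Delta_{h_1}\cdots\Delta_{h_d}P$ is independent of the base point and additive in each argument. Say that $P$ has *level $s$* if $\Lambda$ vanishes on $(J_\tau\Omega)^d$ for at least $s$ values of $\tau$. We prove the statement for level $s$ and all $\varepsilon$, by downward induction from $s=dD+1$ to $s=0$.

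At level $dD+1$, any $d$ spanning vectors are all fixed by one of these $s$ maps $J_\tau$. So $\Lambda=0$ and $\deg P\le d-1$, and the induction on $d$ applies.

Assume the statement at level $s+1$. Let $P$ have level $s$, witnessed by a set $I$ of size $s$, and suppose that $\mathbb E_\tau\operatorname{dev}_\tau(e(P))>\varepsilon$. Each deviation is at most $2$. So if $n>4s/\varepsilon$, some $\tau_0\notin I$ has deviation greater than $\varepsilon/2$. Then $e(P)$ has mean $b$ with $|b|>\varepsilon/4$ on some coset $x_0+J_{\tau_0}\Omega$.

For $w\in J_{\tau_0}\Omega$ put
$$P_w(x)=P(x)-P(x_0+w+J_{\tau_0}x).$$
Then $\mathbb E_w\,e(P_w(x))=\bar b\,e(P(x))$ for every $x$. The polynomial $P_w$ has degree at most $d$, and its form is
$$\Lambda(h_1,\dots,h_d)-\Lambda(J_{\tau_0}h_1,\dots,J_{\tau_0}h_d).$$
This vanishes on $(J_{\tau_0}\Omega)^d$. It also vanishes on $(J_\tau\Omega)^d$ for $\tau\in I$, because $J_{\tau_0}$ preserves $J_\tau\Omega$. So $P_w$ has level $s+1$.

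For large $n$, the statement at that level gives $\mathbb E_\tau\operatorname{dev}_\tau(e(P_w))\le\varepsilon^2/4$ for every $w$. By convexity, $\mathbb E_\tau\operatorname{dev}_\tau(e(P))\le\varepsilon^2/(4|b|)<\varepsilon$, a contradiction. ∎

## 4. The reduction for Theorem 1

Fix any $C$-invariant distribution $\mu$ with rational probabilities and support $Q$. Every pair of coordinates is uniform under $\mu$.

We reduce from Label Cover, using constants $m\ge2$, $n$ and $M$. They are chosen in this order: first $m$ and $n$, then the Label Cover soundness (which fixes $A$ and $A'$), and last $M$.

**Function spaces.** Put $D=(p-1)m$ and $Z=\mathbb F_p^m$.

* $Y$ is the space of functions $A^n\to\mathbb F_p$ of the form $\sum_{\tau}\varphi_\tau(a_\tau)$.
* $X$ is the span of the functions $A^n\to G$ that depend on at most $D$ coordinates.
* $\mathcal X=X^M$. For $\xi\in X$, let $[\xi]_i\in\mathcal X$ have $\xi$ in block $i$ and zero elsewhere.

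Regard $y\in Y^m$ as a map $A^n\to Z$. Every $\nu:Z\to G$ is an ordinary polynomial of degree at most $D$ in $m$ variables, so $\nu\circ y\in X$.

For a position $(i,\tau)\in[M]\times[n]$, define $\tilde Y$ and $\tilde X$ in the same way with the $\tau$-th factor $A$ replaced by $A'$. Let $\tilde{\mathcal X}$ be $\mathcal X$ with block $i$ replaced by $\tilde X$. A map $\pi:A\to A'$ induces linear pullbacks $\pi^*:\tilde Y\to Y$ and $\pi^*:\tilde{\mathcal X}\to\mathcal X$.

**Variables.** For every array $\mathbf u\in U^{M\times n}$ and every $x\in\mathcal X$, take a $G$-valued symbol $f(\mathbf u,x)$. For every array $\mathbf v$ with one entry in $V$ and the rest in $U$, take symbols $\tilde f(\mathbf v,\tilde x)$, where $\tilde x$ ranges over the space $\tilde{\mathcal X}$ for that position. Impose the equations
$$f(\mathbf u,x+[b]_i)=f(\mathbf u,x)+b\qquad\text{for all constants }b\in G\text{ and all }i, \tag{4}$$
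$$f(\mathbf u,\pi^*\tilde x)=\tilde f(\mathbf v,\tilde x). \tag{5}$$
Equation (5) is imposed whenever $(u_{i\tau},v,\pi)$ is an edge and $\mathbf v$ is $\mathbf u$ with entry $(i,\tau)$ replaced by $v$.

Suppose a labeling satisfies all edges, and let $a^{(i)}\in A^n$ be the labels of row $i$ of $\mathbf u$. Then the *honest* tables $f(\mathbf u,x)=\sum_ix_i(a^{(i)})$, with $\tilde f$ defined likewise, satisfy (4) and (5).

Each equation says that two symbols differ by a constant, so graph search decides whether the system is consistent. If it is not, the Label Cover instance is unsatisfiable, and we output all $|G|^k$ shifts of one tuple of variables. Otherwise we keep one variable per connected component, which turns every symbol into a literal. We take $k$ disjoint copies $f_1,\dots,f_k$ of this construction.

**Tuples.** Let $\mathcal C\le\mathcal X^k$ consist of the tuples whose $k$ values lie in $C$ in every block and at every point of $A^n$. Each projection $C\to G^2$ has a linear right inverse. Applying it pointwise shows that $\mathcal C$ is pairwise independent.

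Sample the following independently:

1. an array $\mathbf u$, whose entries are the $U$-endpoints of independent uniform edges;
2. uniform $i\in[M]$, $y\in Y^m$ and $c\in\mathcal C$;
3. a map $\nu=(\nu_1,\dots,\nu_k):Z\to Q$ with independent values of law $\mu$.

Output the tuple
$$\big(f_j(\mathbf u,\;c_j+[\nu_j\circ y]_i)\big)_{j=1}^k. \tag{6}$$
Listing all outcomes with their multiplicities takes polynomial time.

**Completeness.** For honest tables, (6) is an element of $C$ plus $\nu(y(a^{(i)}))$. It lies in $C+Q=Q$.

## 5. Soundness

Put $\delta=\varepsilon/(3|G|^k)$ and $r=k-1$. Suppose that some assignment violates the conclusion of Theorem 1 for a set $S$. Then some nontrivial character $(\chi_1,\dots,\chi_k)$ of $G^k$, supported in $S$, has expectation at least $3\delta$ in absolute value on the tuple (6).

Renumber so that $\chi_1$ is nontrivial, and fix $g\in G$ with $\chi_1(g)\ne1$. Write $F_j=\chi_j\circ f_j(\mathbf u,\cdot)$ and $F=F_1$; these functions depend on $\mathbf u$. Let
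$$\beta(\mathbf u,i,y)=\mathbb E_{c,\nu}\prod_jF_j(c_j+[\nu_j\circ y]_i).$$
Call $(\mathbf u,i)$ *good* if $\mathbb E_y|\beta|\ge2\delta$. A random pair is good with probability at least $\delta$. For a good pair, $\Pr_y[|\beta|\ge\delta]\ge\delta$.

We will find a labeling whose value is bounded below independently of $A$, $A'$ and $M$.

**Two families of projections.** Fix $(\mathbf u,i)$ and expand $F=\sum_\alpha\hat F(\alpha)\zeta^{\alpha}$ over the linear functionals $\alpha$ on $\mathcal X$. Each $\alpha$ induces a functional on $G^Z$ and a functional on $Y$:
$$\alpha^y(\xi)=\alpha([\xi\circ y]_i),\qquad\gamma_\alpha(\varphi)=\alpha([\varphi g]_i).$$
A functional on $G^Z$ has the form $\omega(\xi)=\sum_z\omega_z(\xi(z))$. Let $|\omega|$ count the cells $z$ with $\omega_z\ne0$. For such an $\omega$, and for $\gamma\in Y^*$, define
$$\Pi^y_\omega F(x)=\mathbb E_{\xi\in G^Z}F(x+[\xi\circ y]_i)\,\zeta^{-\omega(\xi)},\qquad\Pi_\gamma F(x)=\mathbb E_{\varphi\in Y}F(x+[\varphi g]_i)\,\zeta^{-\gamma(\varphi)}.$$
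These are the orthogonal projections onto the characters with $\alpha^y=\omega$ and with $\gamma_\alpha=\gamma$, respectively. They commute, and they are contractions in $U^r$ and $L^\infty$.

### Step 1. A component on few cells

**Lemma 9.** There are an integer $\rho\ge1$ and a number $0<\theta<1$, depending only on $\mu$ and $\delta$, such that $|\beta(\mathbf u,i,y)|\ge\delta$ implies $\|\Pi^y_\omega F\|_{U^r}\ge4\theta$ for some $\omega$ with $|\omega|\le\rho$.

*Proof.* We use a replacement argument of the kind in [Mos]. Let $h_j(c_j,\nu_j)$ be the result of applying $T_{1-\eta}$, in the variable $\nu_j\in G^Z$, to $F_j(c_j+[\nu_j\circ y]_i)$. The functions with $j\notin S$ equal $1$. Applying (1) to the $S$-marginal of $\mu$ for each fixed $c$, we can choose $\eta=\eta(\mu,\delta)$ so that $|\mathbb E\prod_jh_j|\ge3\delta/4$.

Let $E_z$ average over $\nu_j(z)$, and put $\partial_z=1-E_z$ and $I_{j,z}=\|\partial_zh_j\|_2^2$. The norm averages over both $c_j$ and $\nu_j$. By Parseval,
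$$\sum_zI_{j,z}\le\max_dd(1-\eta)^{2d}\le1/\eta.$$
Choose $\kappa>0$ with $2\cdot4^kk\sqrt\kappa/\eta\le\delta/4$, and let $H=\{z:\max_jI_{j,z}>\kappa\}$. Then $|H|\le\rho:=\lceil k/(\eta\kappa)\rceil$.

For each $z\notin H$ in turn, change the law of $\nu(z)$ from $\mu$ to the uniform law on $G^k$. In every intermediate distribution, the $k$ inputs $(c_j,\nu_j)$ are uniform and pairwise independent. To bound the effect of one change, expand $\prod_j(E_zh_j+\partial_zh_j)$.

A term with at most two factors $\partial_zh_j$ involves at most two coordinates of $\nu(z)$, so its expectation does not change. Now take a term with three such factors, at indices $j_1,j_2,j_3$. Under either law, its expectation has absolute value at most
$$2^k\|\partial_zh_{j_1}\cdot\partial_zh_{j_2}\|_2\,\|\partial_zh_{j_3}\|_2=2^k\sqrt{I_{j_1,z}I_{j_2,z}I_{j_3,z}}\le2^k\sqrt\kappa\sum_jI_{j,z}.$$
The equality uses pairwise independence. Summing over terms and over $z\notin H$, the total change is at most $2\cdot4^kk\sqrt\kappa/\eta\le\delta/4$.

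Let $h'_j$ be $h_j$ averaged over all cells outside $H$. We have shown that $|\mathbb E\prod_jh'_j|\ge\delta/2$. Also,
$$h'_1(c_1,\nu_1)=\sum_{\omega\text{ supported in }H}(1-\eta)^{|\omega|}\,\zeta^{\omega(\nu_1)}\,\Pi^y_\omega F(c_1).$$
This sum has at most $|G|^\rho$ terms. So for some such $\omega$ and some fixed $\nu$,
$$\Big|\mathbb E_c\,\Pi_\omega^yF(c_1)\prod_{j\ge2}h_j'(c_j,\nu_j)\Big|\ge\frac{\delta}{2|G|^\rho}.$$
Lemma 6 completes the proof, with $\theta=\delta/(8|G|^\rho)$. ∎

From now on let $\Theta=\theta^{2^r}$.

### Step 2. From cells to labels

For $\gamma\in Y^*$ and $\tau\in[n]$, let
$$L_\tau(\gamma)=\{b\in A:\gamma(\mathbf 1[a_\tau=b])\ne0\}.$$
Call $\gamma$ *sparse* if $|L_\tau(\gamma)|\le\rho$ for every $\tau$.

**Lemma 10.** If $m$ is large enough in terms of $\rho,\Theta,\delta$, then every good pair $(\mathbf u,i)$ has a sparse $\gamma$ with $\gamma(1)\ne0$ and $\|\Pi_\gamma F\|_{U^r}\ge3\theta$.

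*Proof.* We first prove two bounds for random $y$. The functional $\alpha^y$ determines $\gamma_\alpha(y_1),\dots,\gamma_\alpha(y_m)$. Hence
$$\gamma_\alpha\ne\gamma_{\alpha'}\quad\Longrightarrow\quad\Pr_y[\alpha^y=(\alpha')^y]\le p^{-m}. \tag{7}$$
The second bound is
$$\gamma_\alpha\text{ not sparse}\quad\Longrightarrow\quad\Pr_y\big[|\alpha^y|\le\rho\big]\le(15/16)^{\lfloor m/(2\rho+2)\rfloor}. \tag{8}$$

To prove (8) we use a rank argument, in the spirit of [KSa]. Consider the bilinear form $B(\varphi,\psi)=\alpha([\varphi\psi g]_i)$ on $Y$. For a fixed $\tau$, it is diagonal on the functions $\mathbf 1[a_\tau=b]$, with $|L_\tau(\gamma_\alpha)|$ nonzero entries. So $\operatorname{rank}B\ge\rho+1$. On the other hand, with $\omega=\alpha^y$,
$$B(y_s,y_t)=\sum_{z\in Z}\omega_z(g)\,z_sz_t,$$
so the matrix $(B(y_s,y_t))_{s,t}$ has rank at most $|\omega|$.

Form disjoint groups of $2\rho+2$ indices. In each group, use half as rows and half as columns. The row functionals $B(y_s,\cdot)$ are linearly independent with probability at least $\prod_{j\ge1}(1-2^{-j})>1/4$. Given that, the square submatrix is uniform, so it is nonsingular with probability greater than $1/4$. The groups are independent, and one nonsingular submatrix forces $|\omega|>\rho$. This proves (8).

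Now define
$$\mathrm{err}(y)=\sum_{\substack{\gamma_\alpha\text{ not sparse}\\|\alpha^y|\le\rho}}|\hat F(\alpha)|^2+\sum_{\substack{\gamma_\alpha\ne\gamma_{\alpha'}\\\alpha^y=(\alpha')^y}}|\hat F(\alpha)|^2|\hat F(\alpha')|^2.$$
By (7), (8) and Parseval, $\mathbb E_y\,\mathrm{err}(y)<\delta\Theta^2$ for large $m$. By Markov's inequality, some $y$ has both $\mathrm{err}(y)\le\Theta^2$ and $|\beta|\ge\delta$. Take $\omega$ from Lemma 9.

Put $w_\gamma=\|\Pi_\gamma\Pi^y_\omega F\|_2^2$ and $W=\sum_\gamma w_\gamma=\|\Pi^y_\omega F\|_2^2$. By (2), $W\ge4^{2^r}\Theta$. Choose $\gamma$ to maximize $w_\gamma$. Then
$$W(W-w_\gamma)\le\sum_{\gamma'\ne\gamma''}w_{\gamma'}w_{\gamma''}\le\mathrm{err}(y)\le\Theta^2.$$
So the 2-bounded function $\Pi^y_\omega F-\Pi_\gamma\Pi^y_\omega F$ has squared $L^2$ norm at most $4^{-2^r}\Theta$. By (2), its $U^r$ norm is at most $\theta$. Therefore
$$\|\Pi_\gamma F\|_{U^r}\ge\|\Pi_\gamma\Pi_\omega^yF\|_{U^r}\ge3\theta.$$

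By (2) again, $w_\gamma\ge3^{2^r}\Theta>\mathrm{err}(y)$, so $\gamma$ is sparse. Finally, (4) gives $F(x+[g]_i)=\chi_1(g)F(x)$. Every $\alpha$ with $\hat F(\alpha)\ne0$ therefore has $\gamma_\alpha(1)\ne0$, and so $\gamma(1)\neq0$. ∎

Fix such an $m$, and for each good pair fix such a functional $\gamma=\gamma(\mathbf u,i)$.

### Step 3. The component survives a projection

Given $(i,\tau)$ and $\pi:A\to A'$, put $\mathcal X'=\pi^*\tilde{\mathcal X}$ and $Y'=\pi^*\tilde Y$. Define $\Pi'_\gamma$ on functions on $\mathcal X'$ by the formula for $\Pi_\gamma$, with $\varphi$ ranging over $Y'$.

**Lemma 11.** Let $n$ be large enough in terms of $p,r,D,\theta$, and let $M$ be large enough in terms of all the other constants. Then with probability at least $\delta/4$ over $\mathbf u$, $i$ and a uniform $\tau\in[n]$, the pair $(\mathbf u,i)$ is good and
$$\|\Pi'_\gamma(F|_{\mathcal X'})\|_2^2\ge\Theta\qquad\text{for every }\pi:A\to A'.$$

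*Proof.* For each $\mathbf u$, Lemma 5 gives $\Phi$ with $\|F-\Phi\|_{U^r}\le\theta/4$ and coefficient sum at most $K=K(p,r,\theta)$. The function $\Phi$ does not depend on $i$. We treat $F-\Phi$ and $\Phi$ separately.

*The function $F-\Phi$.* The quantity $\|F-\Phi\|_{U^r}^{2^r}$ is the mean of a $2^{2^r}$-bounded function on $\mathcal X^{r+1}=(X^{r+1})^M$. Replacing $\mathcal X$ by $\mathcal X'$ conditions this mean on an event about block $i$ alone.

Apply Lemma 7 with $M$ large. For every $\mathbf u$ and all but a $\delta/2$ fraction of $i$, every such conditioning changes the mean by at most $(\theta/4)^{2^r}$. For these $i$,
$$\|(F-\Phi)|_{\mathcal X'}\|_{U^r}\le\theta/2\qquad\text{for all }\tau\text{ and }\pi. \tag{9}$$
So with probability at least $\delta/2$, the pair $(\mathbf u,i)$ is good and satisfies (9). Fix such a pair.

*The function $\Phi$.* By Lemma 10 and contraction, $\|\Pi_\gamma\Phi\|_{U^r}\ge11\theta/4$. We can write $\|\Pi_\gamma\Phi\|_{U^r}^{2^r}=\mathbb E_\Omega\Psi$, where $\Omega=\mathcal X^{r+1}\times Y^{2^r}$ and
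$$\Psi\big(x,(h_j),(\varphi_I)\big)=\prod_{I\subseteq[r]}\mathrm{conj}^{|I|}\Big(\Phi\Big(x+\sum_{j\in I}h_j+[\varphi_Ig]_i\Big)\,\zeta^{-\gamma(\varphi_I)}\Big).$$
The function $\Psi$ is a combination of polynomial phases of degree at most $r-1$, with coefficient sum at most $K^{2^r}$. It does not depend on $\tau$.

Fix a label $b_0\in A$. Let $J_\tau$ substitute $a_\tau=b_0$ in each $Y$-coordinate of $\Omega$ and in block $i$ of each $\mathcal X$-coordinate. These maps are commuting linear idempotents. Since $X$ and $Y$ are spanned by functions of at most $D$ coordinates, $\Omega$ is an $(n,D)$-space.

Choose $n$ by Lemma 8 with error $\Theta/(2K^{2^r})$. Then $\operatorname{dev}_\tau(\Psi)\le\Theta$ for at least half of all $\tau$. For every $\pi$, the subspace $\Omega'=(\mathcal X')^{r+1}\times(Y')^{2^r}$ contains $J_\tau\Omega$, because a function that ignores $a_\tau$ is a pullback. For these $\tau$, (3) gives
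$$\|\Pi'_\gamma(\Phi|_{\mathcal X'})\|_{U^r}^{2^r}=\mathbb E_{\Omega'}\Psi\ge(11\theta/4)^{2^r}-\Theta\ge(2\theta)^{2^r}.$$
Together with (9), this yields $\|\Pi'_\gamma(F|_{\mathcal X'})\|_{U^r}\ge\theta$. Now apply (2). ∎

### Step 4. Decoding

Sample $i$, $\tau$ and all entries of the array other than entry $(i,\tau)$. Use this one sample for all vertices, and label each vertex independently as follows.

* **A vertex $u\in U$.** Insert $u$ at position $(i,\tau)$ to get $\mathbf u$. If $(\mathbf u,i)$ is good, choose a uniform label in $L_\tau(\gamma(\mathbf u,i))$.
* **A vertex $v\in V$.** Insert $v$ to get $\mathbf v$, and let $\tilde F=\chi_1\circ\tilde f_1(\mathbf v,\cdot)$. Define $\Pi_{\tilde\gamma}$ on $\tilde{\mathcal X}$ as before, for $\tilde\gamma\in\tilde Y^*$. By Parseval, at most $1/\Theta$ functionals satisfy $\|\Pi_{\tilde\gamma}\tilde F\|_2^2\ge\Theta$. Choose one uniformly, and output any $b'\in A'$ with $\tilde\gamma(\mathbf 1[a_\tau=b'])\ne0$.

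Whenever a choice is impossible, use an arbitrary label.

For a uniform edge $(u,v,\pi)$, the triple $(\mathbf u,i,\tau)$ is distributed as in Lemma 11. Suppose the event of that lemma occurs, and put $\tilde\gamma=\gamma\circ\pi^*$. A linear map sends the uniform measure to the uniform measure on its image. So (5) gives
$$\|\Pi_{\tilde\gamma}\tilde F\|_2^2=\|\Pi'_\gamma(F|_{\mathcal X'})\|_2^2\ge\Theta,$$
and $v$ chooses this $\tilde\gamma$ with probability at least $\Theta$.

Since $\tilde\gamma(1)=\gamma(1)\ne0$, a suitable label $b'$ then exists. It satisfies
$$0\ne\tilde\gamma(\mathbf 1[a_\tau=b'])=\sum_{b\in\pi^{-1}(b')}\gamma(\mathbf 1[a_\tau=b]).$$
Hence some $b\in L_\tau(\gamma)$ has $\pi(b)=b'$, and $u$ chooses it with probability at least $1/\rho$.

The expected fraction of satisfied edges is therefore at least $\sigma:=\delta\Theta/(4\rho)$. This number depends only on $\mu$ and $\varepsilon$. Using Fact A with this $\sigma$, and then choosing $M$ by Lemma 11, proves Theorem 1. ∎

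## 6. Sparse predicates, adaptive PCPs and Label Cover

We use a simple criterion.

**Observation.** Suppose that $Q\supseteq C$. Suppose also that for each $j\in S$ and each $g$ in a fixed basis of $G$, the set $Q_S$ contains $C_S+g\mathbf 1_{\{j\}}$. Then $Q_S$ has no Abelian embedding.

Indeed, comparing $c$ with $c+g\mathbf 1_{\{j\}}$ gives $\sigma_j(c_j)=\sigma_j(c_j+g)$. Since $c_j$ takes every value in $G$, the map $\sigma_j$ is constant.

**Proof of Theorem 4(a).** Let $|G|=q=p^s$. Let $B$ consist of $0$ and the $ks$ vectors $g\mathbf 1_{\{j\}}$, and put $Q=C+B$. Related perturbations of linear predicates appear in [TY, Hua, BKT]. By the Observation and Theorem 1, $Q$ is approximation resistant on satisfiable instances. Also $|Q|\le|C|(1+ks)$, so it remains to choose $C$.

For $q=2$, take $k$ distinct nonzero linear forms on $\mathbb F_2^{\lceil\log_2(k+1)\rceil}$. Their joint values form a pairwise independent subgroup of size at most $2k$.

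In general, let $\mathbb K$ be the smallest field of characteristic $p$ with $|\mathbb K|\ge\max(q,k)$. Choose distinct $\lambda_1,\dots,\lambda_k\in\mathbb K$ and an $\mathbb F_p$-linear surjection $\ell:\mathbb K\to G$. Then
$$C=\{(a+\ell(\lambda_jb))_j:a\in G,\ b\in\mathbb K\}$$
is pairwise independent, and $|C|\le q\max(q,pk)$. ∎

**Proof of Theorem 4(b).** Here we use Chen's adaptive step directly. Let $k'=k-1$, and let $C\le\mathbb F_2^{k'}$ be pairwise independent with $|C|\le2k'$. Let $\mu$ be the equal mixture of the uniform laws on $C$ and on $\mathbb F_2^{k'}$. Its support has no Abelian embedding. Use the tables of Section 4 for this $\mu$, rejecting outright if (4) and (5) are inconsistent.

The verifier samples $\mathbf u,i,y,c$ and a uniform $\psi:Z\to\mathbb F_2$. It first reads the bit $b=f_1(\mathbf u,[\psi\circ y]_i)$. It draws $\nu(z)$ uniformly from $C$ when $\psi(z)=b$, and uniformly from $\mathbb F_2^{k'}$ otherwise. It then reads the $k'$ bits in (6) and accepts if they form an element of $C$.

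An honest proof has $b=\psi(y(a^{(i)}))$. So $\nu(y(a^{(i)}))\in C$, and the verifier always accepts.

For soundness, suppose the verifier used a fixed bit $b$ in place of the first answer. Averaged over $\psi$, the values $\nu(z)$ would be independent with law $\mu$. By Section 5, it would accept with probability at most $|C|/2^{k'}+\varepsilon$. Summing over the two values of $b$ bounds the true acceptance probability by $8(k-1)/2^k+2\varepsilon$. For small $\varepsilon$ this is at most $8k/2^k$. ∎

For the optimality claim, note that for each random string an adaptive verifier accepts on a disjoint union of conjunctions of at most $k$ literals. The algorithm of [CMM] therefore approximates its maximum acceptance probability within a factor $\Omega(k/2^k)$.

**Proof of Theorem 3.** Let $G=\mathbb F_q$ with $q=2^s$ large. Put $k=q$ and $t=4s$, and let $C=\{(a+\lambda b)_{\lambda\in\mathbb F_q}:a,b\in\mathbb F_q\}$.

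There is a family $\mathcal T$ of $O(s^3)$ subsets of $[k]$ such that, for every $t$-set $S$ and every $j\in S$, some $T\in\mathcal T$ has $T\cap S=\{j\}$. Indeed, a random set of density $1/t$ works for a given pair $(S,j)$ with probability at least $1/(3t)$, and there are at most $tq^t$ pairs.

Let $B$ consist of $0$ and the vectors $g\mathbf 1_T$, for $T\in\mathcal T$ and $g$ in an $\mathbb F_2$-basis of $G$. Put $Q=C+B$, so that $|Q|\le c_0q^2s^4$ for an absolute constant $c_0$. By the Observation, $Q_S$ has no Abelian embedding when $|S|=t$. Apply Theorem 1 with $\varepsilon=q^{-t}$.

As in [Cha], form the constraint-variable game. The left vertices are the tuples, with labels in $Q$. The right vertices are the variables, with labels in $G$. An edge checks one coordinate of one tuple. Completeness is perfect.

In the unsatisfiable case, fix labels for the variables. The probability that some element of $Q$ agrees with a random tuple in at least $t$ coordinates is at most
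$$|Q|\binom qt\cdot2q^{-t}\le\frac{2|Q|}{t!}\le\frac1q.$$
So the game has value at most $(t+1)/q$.

Given $R$, take the largest $s$ with $c_04^ss^4\le R$. Then $q=\Omega(\sqrt R/\log^2R)$, and the value is $O(\log^3R/\sqrt R)$. ∎

## 7. Random predicates: proof of Theorem 2

We place a sparse hard predicate in the first few coordinates of $P$. The other coordinates hold auxiliary variables, arranged so that their values cannot affect the soundness.

Let $k$ be large, and put $t=\lfloor k^{1/3}/2\rfloor$ and $N=k-t$. Then $\min(\lambda,1-\lambda)\ge2^{-t/2}$. Let $Q\subseteq\mathbb F_2^t$ be the predicate constructed for Theorem 4(a), so $|Q|\le2t(t+1)$. For $w\in\mathbb F_2^N$ define
$$P_w=\{x\in\mathbb F_2^t:(x,w)\in P\},\qquad\phi(w)=|P_w|/2^t,\qquad W=\{w:Q\subseteq P_w\}.$$
Let $\phi_j$ be the part of the Fourier expansion of $\phi$ of degree exactly $j$. In particular, $\phi_0=|P|/2^k$.

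**Lemma 12.** With probability $1-o(1)$, there is a rational distribution $\mathcal D$ on $W$ with $\mathbb E_{w\sim\mathcal D}\,\phi_j(w)=0$ for all $1\le j\le N$.

*Proof.* We first show that, with probability $1-o(1)$,
$$\phi(w)\ge\lambda/2\ \text{ for all }w,\qquad\|\phi_j\|_\infty^2\le2^{N/2}\|\phi_j\|_2^2\ \text{ for all }j\ge1. \tag{10}$$
By Chernoff's bound, the first statement fails with probability at most $2^N\exp(-2^{t/2}/8)=o(1)$.

For the second, put $d=\binom Nj$. If $d\le2^{N/2}$, it follows from Cauchy–Schwarz. Otherwise, write $\phi_j=\Pi\xi$, where $\xi=\phi-\lambda$ and $\Pi$ is the matrix of the projection onto degree $j$. This matrix has rank $d$, and its diagonal entries all equal $d/2^N$. The entries of $\xi$ are independent, have mean zero, and lie in an interval of length one. Their variance is $v=\lambda(1-\lambda)2^{-t}\ge2^{-2t}$.

The quadratic form $\xi^{\mathsf T}\Pi\xi=2^N\|\phi_j\|_2^2$ has mean $vd$ and variance at most $2\sum_{w,w'}\Pi_{ww'}^2=2d$. By Chebyshev's inequality,
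$$\Pr\big[\|\phi_j\|_2^2<vd/2^{N+1}\big]\le8/(v^2d)\le2^{4t+3-N/2}.$$
Each row of $\Pi$ has squared length $d/2^N$. Hoeffding's inequality and a union bound over $w$ give
$$\Pr\big[\|\phi_j\|_\infty^2>Nd/2^N\big]\le2^{N+1}\exp(-2N).$$
Outside these two events, $\|\phi_j\|_\infty^2/\|\phi_j\|_2^2\le2N/v\le2^{N/2}$. A union bound over $j$ proves (10). It also shows that some $\phi_j$ with $j\ge1$ is nonzero.

Now condition on a function $\phi$ with these properties. The fibers $P_w$ are then independent uniform sets of prescribed sizes, each at least $\lambda2^{t-1}\ge2|Q|$. So the events $w\in W$ are independent, and each has probability at least
$$(\lambda/4)^{|Q|}\ge2^{-2t^3}\ge2^{-k/4}.$$

Let $h$ be a nonzero real linear combination of $\phi_1,\dots,\phi_N$. By (10), orthogonality and Cauchy–Schwarz, $\|h\|_\infty^2\le N2^{N/2}\|h\|_2^2$. Since $h$ has mean zero,
$$\|h\|_2^2\le\|h\|_\infty\|h\|_1\le2\|h\|_\infty^2\Pr[h<0].$$
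Hence $h$ is negative on at least $2^{N/2}/(2N)$ points.

The sets $\{h<0\}$ form a family of VC dimension at most $N$. By the Sauer–Shelah lemma there are at most $2^{N(N+1)}$ of them. The probability that $W$ misses one of them is at most
$$2^{N(N+1)}\exp\big(-2^{N/2-k/4}/(2N)\big)=o(1).$$

If $W$ meets them all, then $W$ is nonempty and no combination $h$ is positive throughout $W$. By the separating hyperplane theorem, $0$ lies in the convex hull of the vectors $(\phi_1(w),\dots,\phi_N(w))$ for $w\in W$. These vectors are rational, so the weights can be chosen rational. ∎

**The reduction.** Fix $P$ and $\mathcal D$ as in Lemma 12. Take the instance that Theorem 1 gives for $Q$, and add $N$ new Boolean variables $s=(s_1,\dots,s_N)$. Sample independently a tuple $L$ of that instance, a point $w\sim\mathcal D$, and a uniform permutation $\pi$ of $[N]$. Output the $k$-tuple of literals
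$$(L,\;w+\pi s).$$

In the satisfiable case, set $s=0$. Then $L\in Q\subseteq P_w$ always, so every constraint holds.

In the unsatisfiable case, fix any assignment. The value of $L$ is $\varepsilon$-close to uniform and is independent of $(w,\pi)$. The fraction of satisfied constraints is therefore at most $\varepsilon+\mathbb E_{w,\pi}\,\phi(w+\pi s)$.

For $I\subseteq[N]$, the number $\mathbb E_\pi(-1)^{\sum_{l\in I}(\pi s)_l}$ depends only on $s$ and $j=|I|$. Call it $\kappa_j(s)$, and note that $\kappa_0(s)=1$. Then
$$\mathbb E_{w,\pi}\,\phi(w+\pi s)=\sum_{j=0}^N\kappa_j(s)\,\mathbb E_{w\sim\mathcal D}\,\phi_j(w)=\phi_0=\frac{|P|}{2^k}.$$
So the value is at most $|P|/2^k+\varepsilon$. This proves Theorem 2. ∎
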